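\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[centering]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{conj}[theor]{Conjecture}
\newtheorem{defi}[theor]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theor]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
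\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\HL}{\mathrm{HL}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\spc}[1]{\langle #1\rangle}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\disc}{disc}

\begin{document}
\title[On the zero dimensional Hodge locus]{On the zero dimensional Hodge locus:\\ Szpiro's conjecture implies Zilber--Pink in abelian type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Zariski closure of the positive dimensional Hodge locus is understood, by work starting with Klingler and Otwinowska. We study the isolated points of the Hodge locus of a subvariety, of any dimension, of a Shimura variety of abelian type.

We prove unconditionally that these points are almost unramified. Away from the subvarieties of product type, the logarithms of their discriminant and of their conductor are bounded by $c\,d^c h^{1-\eta}$, where $d$ is the degree and $h$ the height. We then show that a weak form of Szpiro's conjecture for abelian varieties, with an arbitrary exponent and a polynomial dependence on the degree of the number field, implies the full Zilber--Pink conjecture over $\Qb$ for all Shimura varieties of abelian type.

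For instance, under this hypothesis, the entire Hodge locus of a Hodge generic subvariety $S$ of $\cA_g$ over $\Qb$ is algebraic if $\dim S\leq g-2$. It is known to be dense otherwise.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation: isolated points of Hodge loci}

The Hodge locus $\HL(S)$ of a polarizable variation of $\ZZ$-Hodge structures on a variety $S$ is the set of points carrying more Hodge tensors than the very general point. It is a countable union of algebraic subvarieties \cite{CDK}, the strict special subvarieties of $S$. When the generic Mumford--Tate group is \emph{non-product}, that is, has a $\QQ$-simple adjoint group, Klingler and Otwinowska \cite{KO} proved that those of positive period dimension have a union which is algebraic or Zariski-dense. The papers \cite{BKU,KU,ES} decide which case occurs. The finiteness arguments in this theory differentiate along a special subvariety, so they say nothing about special points.

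The expected behaviour of these points is part of the Zilber--Pink conjecture. Let $\Sh$ be a connected Shimura variety. For an irreducible subvariety $V\subset\Sh$, let $\spc V$ be the smallest special subvariety of $\Sh$ containing $V$, and let $\delta(V)=\dim\spc V-\dim V$. Subvarieties are always closed.

\begin{defi}
Let $S\subset \Sh$ be irreducible. An irreducible $Z\subset S$ is \emph{atypical} if $\delta(Z)<\delta(S)$. It is \emph{optimal} if $\delta(V)>\delta(Z)$ for all irreducible $V$ with $Z\subsetneq V\subset S$. A point $s\in S$ is an \emph{isolated Hodge point} of $S$ if it is an isolated point of $S\cap\spc s$.
\end{defi}

Optimal points are isolated Hodge points. If $S$ is defined over $\Qb$, its isolated Hodge points are algebraic.

\begin{conj}[Zilber--Pink]\label{ZP}
The variety $S$ has finitely many optimal subvarieties. In particular it has finitely many maximal atypical subvarieties.
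\end{conj}

The Andr\'e--Oort conjecture \cite{PST} and the Andr\'e--Pink--Zannier conjecture in abelian type \cite{RY} are special cases. For the full statement progress has mostly concerned curves: asymmetric curves in $Y(1)^n$ \cite{HP12}, curves with a multiplicative degeneration \cite{DO}, and recently all curves over $\Qb$ in $\cA_2$ \cite{OA1,OA2} and in $Y(1)^3$ \cite{Pa}. The strategy of Habegger--Pila \cite{HP16} and Daw--Ren \cite{DR} applies in any dimension, but it assumes several arithmetic statements about optimal points. The deepest is a lower bound for their Galois orbits, for which one needs an upper bound for their heights.

\subsection{Main results}

We derive such a bound from a classical Diophantine inequality which makes no reference to Hodge classes. Let $A$ be a semistable abelian variety over a number field $K$. Write $h_F(A)$ for its stable Faltings height, and put
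$$D(A/K)=\log|\disc K|+\sum_{\fp\text{ bad}}\log N\fp\;.$$

\begin{conj}[Szpiro, weak form]\label{Sz}
For every $g$ there is a constant $c$ such that, for every semistable principally polarized abelian variety $A$ of dimension $g$ over a number field $K$ of degree $d$,
\begin{equation}\label{szp}
h_F(A)\leq c\,d^c\,\bigl(1+D(A/K)\bigr)\;.
\end{equation}
\end{conj}

This is the arithmetic analogue of the Arakelov inequality of Faltings and Deligne. The generalized Szpiro conjecture, see \cite{Hi}, predicts more: the coefficient of $D(A/K)$ should be $c/d$. By Weil restriction, Conjecture \ref{Sz} also follows from an inequality $h_F(B)\leq c(\dim B)^c(1+\log N_B)$ for all abelian varieties $B$ over $\QQ$, where $N_B$ is the conductor.

\begin{theor}\label{main}
Assume Conjecture \ref{Sz}. Then Conjecture \ref{ZP} holds for every subvariety defined over $\Qb$ of every Shimura variety of abelian type.
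\end{theor}

Let $\cA$ be the moduli space of principally polarized abelian varieties of dimension $g$ with full level $12$ structure. For $s\in\cA(\Qb)$ the fiber $A_s$ is semistable over $\QQ(s)$. We put
$$d(s)=[\QQ(s):\QQ],\qquad h(s)=\max(1,h_F(A_s)),\qquad D(s)=D(A_s/\QQ(s))\;.$$
The height bound behind Theorem \ref{main} holds for typical points as well.

\begin{theor}\label{height}
Assume Conjecture \ref{Sz} in dimension $g$. For every irreducible $S\subset\cA_{\Qb}$ there is a constant $c$ such that $h(s)\leq c\,d(s)^c$ for all isolated Hodge points $s$ of $S$.
\end{theor}

The reason is that an isolated Hodge point of large height has a much smaller discriminant and conductor than \eqref{szp} allows. This is unconditional. Let $S^{\rm prod}$ be the union of the positive dimensional irreducible subvarieties of $S$ whose generic Mumford--Tate group does not have a $\QQ$-simple adjoint group.

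\begin{theor}\label{uncond}
Let $S\subset\cA_{\Qb}$ be irreducible.
\begin{itemize}
\item[(a)] There are $c,\eta>0$ such that $D(s)\leq c\,d(s)^c\,h(s)^{1-\eta}$ for every isolated Hodge point $s$ of $S$ outside $S^{\rm prod}$.
\item[(b)] For every $c>0$, only finitely many optimal points of $S$ outside $S^{\rm prod}$ satisfy \eqref{szp}.
\end{itemize}
\end{theor}

\begin{rem}
We do not prove Conjecture \ref{ZP} unconditionally, and we prove nothing about variations which are not of abelian type. Proofs of the $abc$ conjecture and of Vojta's conjecture have just been announced \cite{OA3}. We do not use them, and we do not know whether they give the polynomial dependence on $d$ in \eqref{szp}. That dependence is essential here.
\end{rem}

\subsection{Examples}

Throughout this subsection we assume Conjecture \ref{Sz}.

\subsubsection{Example 1: the closure of the whole Hodge locus}
The dichotomy of \cite{KO} extends to all special subvarieties, and no longer needs the non-product assumption.

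\begin{cor}\label{cor1}
Let $\Sh$ be of abelian type and let $S\subset\Sh$ be a Hodge generic irreducible subvariety defined over $\Qb$.
\begin{itemize}
\item[(a)] Either $\HL(S)$ is a finite union of strict special subvarieties of $S$, or it is Zariski-dense in $S$.
\item[(b)] The first case occurs if $\dim S$ is less than the codimension of every strict special subvariety of $\Sh$.
\end{itemize}
\end{cor}

If the group of $\Sh$ is non-product and the hypothesis of (b) fails, then $\HL(S)$ is analytically dense by \cite{KU,ES}. So (b) is then a complete criterion. For $\cA_g$, $g\geq2$, the least codimension is $g-1$. Hence $\HL(S)$ is algebraic exactly when $\dim S\leq g-2$.

\subsubsection{Example 2: Noether--Lefschetz loci and Jacobians}
Let $S$ be a Hodge generic subvariety of dimension $m$, defined over $\Qb$, of a moduli space of polarized K3 surfaces. Then the surfaces of Picard number at least $m+2$ are not Zariski-dense in $S$. Similarly, the curves whose Jacobian is isogenous to a product of elliptic curves are not Zariski-dense in $\mathcal M_g$ for $g\geq7$. In both cases a dimension count shows that these points lie on atypical subvarieties.

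\subsection{Ingredients and strategy}

Granville and Stark \cite{GS} observed that singular moduli generate fields of small discriminant, so that a uniform $abc$ conjecture bounds their height. Their discriminants are computed by class field theory. Nothing of this kind is available for a general isolated Hodge point $s$. We bound its ramification by a transcendence argument instead.

\subsubsection{Ramification produces relations}
Let $\lambda$ be a de Rham Hodge tensor defining the Hodge Lie algebra of $s$. If a prime of good reduction ramifies in $\QQ(s)$, then $s$ is congruent to a conjugate $s'\neq s$. As $\lambda$ is crystalline, parallel transport from $s$ to $s'$ carries $\lambda$ \emph{exactly} to its conjugate. At a prime of bad reduction, the monodromy operator lies in the Hodge Lie algebra. In both cases we obtain an analytic relation whose shape does not depend on the prime.

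\subsubsection{Interpolation}
If one relation holds at primes carrying a sizeable part of the height, an auxiliary polynomial forces it to hold identically on an algebraic variety of low complexity (Proposition \ref{interp}). This is a version of the $G$-function method of Bombieri and Andr\'e \cite{Bo,An89}. We borrow two ideas from \cite{OA1,OA2}: to compare a point with one of its conjugates, and to run the method on varieties of decreasing dimension. There the series are expanded at one point of a curve. Here they are expanded along the diagonal of $\cA\times\cA$ and along the boundary strata, which makes the dimension of $S$ irrelevant.

\subsubsection{Monodromy and counting}
An identical relation is possible only if the Hodge group of $s$ contains a simple factor of a monodromy group (Theorem \ref{key}). Such factors are removed by freezing the corresponding coordinate of the period of $s$ (Proposition \ref{flat}). This proves Theorem \ref{height}. Theorem \ref{main} then follows by the counting argument of \cite{HP16,DR}. Several steps need a polynomial bound for the Hodge Lie algebra of an arbitrary abelian variety. We deduce it from the theorems of Masser and W\"ustholz (Proposition \ref{MW}), in the spirit of the use of Faltings' theorems in \cite{RY}.

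\subsection{Organization of the paper}
Section \ref{not} fixes notation. Section \ref{tensors} bounds Hodge tensors, and Section \ref{secinterp} proves the interpolation statement. Section \ref{ram} bounds the ramification, and Section \ref{secflat} treats products. The results above are proved in Section \ref{final}.

\section{Some notation}\label{not}

We fix an embedding $\Qb\subset\CC$. The letter $c$ denotes a constant which depends only on fixed data and may change from line to line.

\subsection{Notation for Hodge structures}

Let $H$ be the first homology of the universal abelian scheme over $\cA$, in any realization, and let $\cT=\End(\End H)$. For $s\in\cA(\CC)$ let $J_s\in\End(H_{s,\RR})$ be the complex structure. Let $\fm_s\subset\End(H_{s,\QQ})$ be the Lie algebra of the Hodge group. It is the smallest algebraic Lie subalgebra over $\QQ$ whose real points contain $J_s$.

For an irreducible $V\subset\cA_\CC$, let $\fm_V$ be the generic Hodge Lie algebra. Let $G_V$ be the Zariski closure of the monodromy of the smooth locus of $V$, and $\fg_V$ its Lie algebra. The group $G_V$ is connected because the level is neat, and it is unchanged by dominant base change. We use the following standard facts \cite{An92,Mo}, for $s$ on a chosen branch of $V$.

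The algebra $\fg_V$ is a semisimple ideal of $\fm_V$. The periods of $V$ lie in the orbit $G_V(\RR)^+\cdot J_s$, and $J_s$ has a non-zero component in each $\QQ$-simple factor of $\fg_V$. Moreover
\begin{equation}\label{sum}
\fm_V=\fm_s+\fg_V,\qquad \dim\spc V=\dim\fm_V^{-1,1},
\end{equation}
and the smallest weakly special subvariety containing $V$ has dimension $\dim\fg_V^{-1,1}$.

Hodge classes on abelian varieties are absolute \cite{De}. They have de Rham and $\ell$-adic realizations, which correspond under the $p$-adic comparison isomorphisms by the theorem of Blasius and Wintenberger \cite{Bl}. For $s\in\cA(\Qb)$ the Hodge classes of $\cT_s$ are defined over $\QQ(s)$. Indeed Galois acts on their lattice through a finite group, and trivially modulo $3$.

\begin{defi}
The pair $(V,s)$ is \emph{reduced} if $\fm_s$ contains no $\QQ$-simple factor of $\fg_V$.
\end{defi}

As $\fm_s$ is rational, it is equivalent to ask that it contain no non-zero ideal of $\fg_V$ after an extension of scalars. Using the $\ell$-adic realization, we see that the condition is invariant under $\mathrm{Aut}(\CC)$. A $\QQ$-simple factor $\fg'$ of $\fg_V$ which normalizes $\fm_s$ is contained in $\fm_s$, since $\fg'\cap\fm_s$ is then an ideal containing $[\fg',\fm_s]\neq0$.

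\subsection{Notation for heights}

Heights are absolute and logarithmic. For a place $v\mid p$ of a number field $L$ we put $|p|_v=1/p$ and $w_v=[L_v:\QQ_p]/[L:\QQ]$. The height of a polynomial is the affine height of its coefficients.

We fix a smooth projective toroidal compactification $\overline\cA$ of $\cA$ over $\ZZ[1/12]$, whose boundary has simple normal crossings. The bundle $H_{\rm dR}$ has a canonical extension, with logarithmic connection and nilpotent residues. This extension already exists on the compactified moduli stack over $\ZZ$ \cite{FC}. On $\cA(\Qb)$, the function $h$ and any ample Weil height bound each other linearly \cite[V.4]{FC}. Consequently the intersection numbers $n_\fp$ of $s$ with the boundary satisfy
\begin{equation}\label{triv}
\sum_\fp n_\fp\log N\fp\leq c\,d(s)h(s),\qquad\text{and}\qquad D(s)\leq c\,d(s)^2h(s)\;.
\end{equation}
The second bound uses Silverman's discriminant inequality \cite{Si}.

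\subsection{Small objects}

We argue by contradiction with sequences, and omit the index. Fix a sequence of real numbers $h\to\infty$. A sequence of positive numbers is \emph{small} if it is at most $h^{o(1)}$. Sums, products and fixed powers of small numbers are small. An algebraic point is small if its degree and height are small. A polynomial in a bounded number of variables is small if its degree, its height and the degree of its field of coefficients are small. An irreducible subvariety of a fixed quasi-projective variety is small if its Chow form is small.

In a bounded number of variables, elimination theory has polynomial bounds for degrees and heights. We use this in the following form; see \cite{KPS} for (S1) and (S2), and \cite{BB} for the Puiseux expansions in (S3).
\begin{itemize}
\item[(S1)] An irreducible variety is small if and only if it is the zero set of small polynomials. Irreducible components of intersections and of singular loci of small varieties are small. So are the closures of their images under a fixed morphism. A small variety has a small point outside any strict closed subset of small degree.
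\item[(S2)] Consider a linear system in a small number of unknowns, with coefficients of small height. If its solution space is defined over a field of small degree, it has a small basis (Cramer's rule). Hence small polynomials without common zero satisfy a B\'ezout identity with small cofactors.
\item[(S3)] Up to any small order, the Puiseux coefficients of a branch of a small curve are small. The same holds for the Taylor coefficients, at a small smooth point of a small variety, of the coordinates and of the normalized horizontal frame of a fixed connection. These Taylor series are bounded by $e^{\sigma}$ on a polydisc of radius $e^{-\sigma}$, for a small $\sigma$. Composition and inversion of formal series preserve smallness up to a small order.
\end{itemize}

\begin{defi}
A sequence of algebraic points $z$ is \emph{generic} in $W$ if $W$ is a small irreducible variety containing $z$, and no subsequence of $z$ lies in small varieties of lower dimension.
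\end{defi}

After passing to a subsequence, which we do freely, every $z$ is generic in some $W$. By (S1), this $W$ is unique for large indices, it is contained in every small variety containing $z$, and $z$ is a smooth point of $W$. A small polynomial which is not identically zero on $W$ is non-zero at $z$. The image of $z$ under a fixed morphism is generic in the closure of the image of $W$.

\section{The size of Hodge tensors}\label{tensors}

Let $s\in\cA(\Qb)$ and let $\fn\subset\End(H_{s,\QQ})$ be a sub-Hodge structure. The trace form is non-degenerate on $\fn$. Let $\pi_\fn\in\cT_s$ be the orthogonal projector onto $\fn$. Let $\Delta(\fn)$ be the absolute discriminant of the trace form on $\fn\cap\End(H_\ZZ)$. Then $\Delta(\fn)\pi_\fn$ is an integral Hodge class, of Hodge norm at most $c\Delta(\fn)$.

Call a symplectic basis of $H_{s,\ZZ}$ \emph{nearly reduced} if its period matrix is at bounded distance from Siegel's fundamental domain. By Masser's matrix lemma \cite{Mas}, the Hodge norm and the Euclidean norm of such a basis differ by a factor at most $c(d(s)h(s))^c$.

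\subsection{The Betti realization}

\begin{prop}\label{MW}
There is a constant $c$, depending only on $g$, such that $\Delta(\fm_s)\leq c(d(s)h(s))^c$ for all $s\in\cA(\Qb)$. In a nearly reduced basis, the entries of $\pi_{\fm_s}$ have numerators and denominators at most $c(d(s)h(s))^c$.
\end{prop}

\begin{proof}
The second claim follows from the first. Put $A=A_s$ and $\fm=\fm_s$. In this proof ``polynomial'' means at most $c(d(s)h(s))^c$.

\smallskip\noindent\emph{Step 1: the Galois algebra.} Let $C$ be the commutant of $\End(A)$ in $\End(H_\ZZ)$. Let $\Lambda_\ell\subset C\otimes\ZZ_\ell$ be the $\ZZ_\ell$-span of the image of Galois. We claim that some integer $b\geq 1$ of polynomial size is divisible by the discriminant of the trace form on $\Lambda_\ell$, for every $\ell$. This is essentially contained in \cite{GR}; here is the argument.

The algebra $\End(A)_\QQ$ is spanned by endomorphisms of polynomial Hodge norm \cite{MW94}. So $C$ has polynomial discriminant. Left multiplication by $J_s$ makes $C$ the homology of an abelian subvariety $A'$ of $A^{2g}$, whose endomorphisms are right multiplications. By Faltings' theorems $\Lambda_\ell$ has finite index in $C\otimes\ZZ_\ell$, and index one for almost all $\ell$. So the $\Lambda_\ell$ define a lattice $\Lambda\subset C$ and an abelian variety isogenous to $A'$ over $\QQ(s)$. The isogeny estimate \cite{MW95} gives $x\in C$ such that $Cx\subset\Lambda$ has polynomial index $b_1$. Then $b_1\in Cx$, hence $b_1C\subset\Lambda$. This proves the claim.

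\smallskip\noindent\emph{Step 2: reduction to a field.} It is enough to find $n$, depending only on $g$, such that $\Delta(\fm)$ always divides $(n!\,b)^n$. Suppose there is none. For each $n$ we then have a point $s$ and a prime $\ell$ with $\ord_\ell\Delta(\fm)>n\ord_\ell(n!\,b)$. Take a non-principal ultraproduct of the rings $\ZZ_\ell$, and invert $b$ and all positive integers. We obtain a valuation ring $R$ in which $\Delta(\fm)$ is not a unit. Let $k$ be an algebraic closure of its residue field; it has characteristic zero. The lattices $\fm\cap\End(H_\ZZ)$ give a Lie subalgebra $\fm_k\subset\End(k^{2g})$ on which the trace form is degenerate. We show that this is impossible.

The trace form on $\Lambda_R$ is unimodular. So $\Lambda_R$ is a direct summand of $\End(R^{2g})$, it contains $\fm_R$, and the algebra $\Lambda_k$ is semisimple. Galois normalizes $\fm\otimes\QQ_\ell$. Hence the socle of the $\fm_k$-module $k^{2g}$ is stable under $\Lambda_k$. It has a $\Lambda_k$-stable complement, which is $\fm_k$-stable and therefore zero. Thus $\fm_k$ acts semisimply. It is reductive, and we may take a Cartan subalgebra $\mathfrak t$ of $\fm_k$ to be diagonal.

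Let $r$ be the rank of $\fm$. The cocharacter space of a maximal torus of the Hodge group is spanned by conjugates of the Hodge cocharacter. It is therefore an $r$-dimensional subspace of $\QQ^{2g}$ spanned by vectors with entries $\pm1$. There are finitely many such subspaces, so we may assume that it does not depend on $n$. Let $\Theta$ be the union of its images under permutations of the coordinates. The eigenvalues of any $X\in\fm$ form a point of $\Theta$, and $0$ is an eigenvalue of $\ad X$ with multiplicity at least $r$. These are polynomial identities, so they hold on $\fm_k$. Hence $\mathfrak t\subset\Theta_k$ and $\dim\mathfrak t\geq r$. It follows that $\mathfrak t$ is defined over $\QQ$, and the trace form is non-degenerate on it. But the radical of the trace form on $\fm_k$ is a non-zero ideal, so it meets $\mathfrak t$ non-trivially. This is a contradiction.
\end{proof}

\subsection{The de Rham realization}

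\begin{prop}\label{dR}
The de Rham realization of $\Delta(\fn)\pi_\fn$ is integral at every finite place, for the lattice given by the canonical extension. In any fixed rational frame of $\cT_{\rm dR}$ defined at $s$, its coordinates have height at most $c(h(s)+\log\Delta(\fn))$.
\end{prop}

\begin{proof}
Put $\lambda=\Delta(\fn)\pi_\fn$ and fix a prime $p$. The class $\lambda$ extends to an integral Hodge class on the Shimura variety of the Mumford--Tate group of $s$. We take as level at $p$ the stabilizer of $H_{\ZZ_p}$, and a neat level away from $p$. Let $\mathcal Z\subset\overline{\mathcal Z}$ be the normalizations, in this Shimura variety, of the Siegel moduli scheme over $\ZZ_{(p)}$ and of its toroidal compactification. We use two results.

First, for an abelian scheme over the ring of integers of a $p$-adic field, a Galois invariant integral tensor on the Tate module corresponds to an integral de Rham tensor. This follows from the Breuil--Kisin functor and its comparison with Dieudonn\'e theory \cite[\S1.1]{Ki}. By \cite{Bl}, the section $\lambda_{\rm dR}$ is therefore integral at all integral points of $\mathcal Z$. As $\mathcal Z$ is normal and flat, $\lambda_{\rm dR}$ is regular on $\mathcal Z$.

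Second, the boundary of $\overline{\mathcal Z}$ is flat over $\ZZ_{(p)}$ \cite[Theorem 4.1.5]{Ma}. Being horizontal, $\lambda_{\rm dR}$ is regular on the generic fiber of $\overline{\mathcal Z}$. So it is regular outside a subset of codimension two, hence on all of $\overline{\mathcal Z}$. This proves integrality at $s$.

At every archimedean place, $\lambda$ is $\Delta(\fn)$ times the orthogonal projector onto a sub-Hodge structure. Its Hodge norm is thus at most $c\Delta(\fn)$. Finally, the Hodge metric has logarithmic singularities. So the positive parts of the logarithmic norms at $s$ of the dual frame have weighted sum at most $c\,h(s)$ over all places.
\end{proof}

\section{An interpolation result}\label{secinterp}

Let $X$ be a bounded set of affine coordinates, one of which is called $a$. Let $W$ be a small irreducible affine variety of dimension $w$, not contained in $\{a=0\}$. A \emph{boundary divisor} of $W$ is a prime divisor $B$ of the normalization of $W$ on which $a$ vanishes. For an integer $T\geq0$ put
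$$I_T=\{f\in\Qb[X]\;:\;\ord_Bf\geq T\ord_Ba\ \text{ for all boundary divisors }B\}\;.$$
Thus $f\in I_T$ if and only if $f/a^T$ is integral over $\Qb[W]$.

\begin{lem}\label{linear}
If $T$ and $L$ are small, then $I_T\cap\Qb[X]_{\leq L}$ is cut out by linear forms of small height.
\end{lem}

\begin{proof}
Let $f\notin I_T$ have degree at most $L$ and arbitrary height. We find a form of small height which vanishes on $I_T$ but not at $f$. Our bounds will not depend on $f$.

Let $W'$ be the closure of the graph of $t=a^T/f$ over $W$. It has small degree. The function $t$ vanishes on some boundary divisor. If $B_0\subset W$ is the image of that divisor, then $B_0\times\{0\}$ is a component of $W'\cap\{a=0\}$. Choose $w-1$ coordinates $u$ which are algebraically independent on $B_0$. Outside a hypersurface of small degree, every value of $u$ is taken at a point $x\in B_0\times\{0\}$ which is isolated in the fiber of $u$ on $W'\cap\{a=0\}$. We can therefore choose such an $x$ with $u(x)$ a vector of small integers.

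A component through $x$ of the fiber of $u$ on $W'$ is then a curve not contained in $\{a=0\}$. Its image in $W$ is a component of $W\cap\{u=u(x)\}$, hence a small curve. This curve has a branch, centered at a point of $W\cap\{a=0\}$, on which $\ord f<T\ord a$. The leading Puiseux coefficient of $f$ on this branch is the required form, by (S3).
\end{proof}

Consider a bounded number of series $E_i=\sum_{j\geq0}a^je_{ij}$ with $e_{ij}\in\QQ[X]$. We assume that $\deg e_{ij}\leq C(j+1)$ for a fixed integer $C$, and that the $e_{ij}$ are small up to any small order $j$. Write $E_i^{<T}$ for the sum of the terms with $j<T$. Each $E_i$ has an order, possibly infinite, along every boundary divisor.

\begin{prop}\label{interp}
Let $z$ be generic in $W$, with $a(z)\neq0$, and let $\sigma,m$ be small positive integers. The following conditions cannot all hold.
\begin{itemize}
\item[(i)] The height of $z$ is at most $\sigma h$.
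\item[(ii)] There is a set $\Sigma$ of finite places such that $\sum_{v\in\Sigma}w_v\log|a(z)|_v^{-1}\geq h/\sigma$. For each $v\in\Sigma$, the point $z$ is $v$-integral and $|E_i^{<T}(z)|_v\leq|a(z)|_v^{T/2}$ for all $i$ and $T$.
\item[(iii)] Along each boundary divisor, some $E_i$ has order at most $m$.
\end{itemize}
\end{prop}

\begin{proof}
Suppose they hold. There are at most $\deg W$ boundary divisors. So some combination $E$ of the $E_i$, with small integer coefficients, has order at most $m$ along each of them. It satisfies the inequality in (ii).

\smallskip\noindent\emph{Step 1: the auxiliary polynomial.} Put
$$M_L=\sum_{j\geq0}a^j\,\Qb[X]_{\leq L+Cj},\qquad\varphi(L,T)=\dim M_L/(M_L\cap I_T)\;.$$
For $T>m$, multiplication by $E^{<T}$ maps $M_L$ to $M_{L+C}/(M_{L+C}\cap I_T)$, and its kernel lies in $I_{T-m}$. So its cokernel has dimension at most $\varphi(L+C,T)-\varphi(L,T-m)$.

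The restrictions to $W$ of the polynomials of degree at most $n$ form a space of dimension between $n^w/w!$ and $(\deg W)(n+1)^w$. Put $\rho=4\sigma^2$, and choose a small integer
$$n>w!\,\kappa,\qquad\text{where }\kappa=(\deg W)\bigl((C+2)(\rho+m+1)\bigr)^w\;.$$
Let $L_i=n+iC$ and $T_i=\rho n+im$ for $0\leq i\leq n$. Modulo $a^T$, the elements of $M_L$ have degree at most $L+(C+1)T$. Hence $\varphi(L_n,T_n)\leq\kappa n^w$. By telescoping, there is an $i<n$ with
$$\varphi(L_{i+1},T_{i+1})-\varphi(L_i,T_i)\leq\kappa n^{w-1}<n^w/w!\;.$$
Put $T=T_{i+1}\geq\rho n$. We obtain a polynomial $P$ of degree at most $n$, non-zero on $W$, and a polynomial $Q$ of small degree, such that
$$f:=P-Q\,E^{<T}\in I_T\;.$$
By Lemma \ref{linear} and (S2) the solutions $(P,Q)$ have a small basis. So we may take $P$ and $Q$ small. As $z$ is generic, $P(z)\neq0$.

\smallskip\noindent\emph{Step 2: the local estimate.} Write $\|\cdot\|_v$ for the maximum of $1$ and the absolute values of the coefficients. We claim that there is a small polynomial $U$ with
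$$|f(z)|_v\leq\|U\|_v\,|a(z)|_v^T\qquad(v\in\Sigma)\;.$$
We may assume $f(z)\neq0$. The closure $W'$ of the graph of $t=a^T/f$ is now small. Since $1/t$ is integral over $\Qb[W]$, the variety $W'$ does not meet $\{t=0\}$. By (S2) there is a small $U$ with $tU=1$ on $W'$. If $|t(z)|_v\leq1$, evaluation at the integral point $(z,t(z))$ gives $|t(z)|_v^{-1}\leq\|U\|_v$. If $|t(z)|_v>1$ this is trivial. The claim follows.

\smallskip\noindent\emph{Step 3: the product formula.} For $v\in\Sigma$ we get $|P(z)|_v\leq\|U\|_v\|Q\|_v|a(z)|_v^{T/2}$. So the height of the non-zero number $P(z)$ is at least
$$\frac{\rho n}{2}\cdot\frac h\sigma-h^{o(1)}=2n\sigma h-h^{o(1)}\;.$$
By (i) it is at most $n\sigma h+h^{o(1)}$. This is a contradiction.
\end{proof}

\section{The ramification of a reduced pair}\label{ram}

\begin{theor}\label{key}
Let $s\in\cA(\Qb)$ be generic in $V$, with $d(s)$ small and $h(s)\leq h^{1+o(1)}$. If $(V,s)$ is reduced, then we cannot have $D(s)\geq h^{1-o(1)}$.
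\end{theor}

In this section $K=\QQ(s)$, $d=d(s)$, and
$$\lambda=\Delta(\fm_s)(1-\pi_{\fm_s})\in\cT_s\;.$$
So $\lambda$ is a Hodge class with kernel $\fm_s$. By Propositions \ref{MW} and \ref{dR}, its de Rham realization is integral and has height $O(h(s)+\log d)$.

\subsection{Two horizontal sections}

A \emph{chart} consists of the following data:
\begin{itemize}
\item[-] a smooth affine scheme $\mathcal X$ over some $\ZZ[1/N_0]$, with \'etale coordinates which include $q_1,\dots,q_r$;
\item[-] a free $\cO_{\mathcal X}$-module $\cE$ with an integrable connection, having at most logarithmic poles along $q_1\cdots q_r=0$, with nilpotent residues;
\item[-] a horizontal section $y$ of $\cE$ on the completion of $\mathcal X_\QQ$ along $Y=\{q_1=\dots=q_r=0\}$.
\end{itemize}
We fix finitely many charts, of two kinds.

\subsubsection{Diagonal charts}
These cover the diagonal of $\cA\times\cA$, and $Y$ is the diagonal. Here $\cE=\Hom(p_1^*\cT,p_2^*\cT)$, and $y$ is the parallel transport.

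\subsubsection{Boundary charts}
These cover the locally closed boundary strata $Y$ of $\overline\cA$, and $q_1\cdots q_r=0$ is the boundary. Here $\cE=\End(H)$, and $y$ is one of the horizontal sections $N_i$ extending the residues along $q_i=0$.

We recall the description of $N_i$ from \cite[III.9 and IV]{FC}. Along $Y$ the universal family is given by Mumford's construction. Let $\mathbf X$ be the character group of its toric part. The weight filtration gives horizontal maps $H\to\mathbf X\otimes\cO$ and $\mathbf X^\vee\otimes\cO\to H$. Through them, a symmetric bilinear form on $\mathbf X$ defines a horizontal endomorphism of $H$. Up to a common sign, the $N_i$ correspond to the generators of the cone attached to $Y$. The forms in the interior of this cone are positive definite. Hence the operators $\sum n_iN_i$ with all $n_i>0$ are non-zero, have square zero, and all have the same image.

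\smallskip
In both cases $y$ converges near $Y$, over $\CC$ and $p$-adically.

\begin{lem}\label{relations}
Let $\iota:\Qb\to\overline{\QQ}_p$ be an embedding with $p\nmid N_0$, inducing the prime $\fp$ of $K$.
\begin{itemize}
\item[(a)] Suppose that $A_s$ has good reduction at $\fp$, and let $\tau$ lie in the inertia group of $\QQ_p$. Then the $p$-adic parallel transport from $\iota s$ to $\tau\iota s$ takes $\iota\lambda$ to $\tau\iota\lambda$.
\item[(b)] Suppose that $s$ reduces modulo $\fp$ to the stratum $Y$ of a boundary chart. Put $n_i=\ord_\fp q_i(s)$. Then $\iota\lambda$ kills $\sum n_iN_i(\iota s)$.
\end{itemize}
\end{lem}

\begin{proof}
(a) The two points have the same reduction $\bar s$. The Berthelot--Ogus isomorphisms identify both de Rham fibers with $\cT_{\rm cris}(\bar s)\otimes\overline{\QQ}_p$, and their composite is the parallel transport \cite{BO,Og}. The $p$-adic realization of $\lambda$ is Galois invariant. By \cite{Bl}, the class $\iota\lambda$ therefore lies in $\cT_{\rm cris}(\bar s)[1/p]$, on which $\tau$ acts trivially.

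(b) The form on $\mathbf X$ corresponding to $\sum n_iN_i$ is the monodromy pairing of $A_s$ at $\fp$. By Coleman and Iovita \cite{CI}, the resulting endomorphism of de Rham homology is Fontaine's monodromy operator, up to a non-zero scalar. That operator kills every class coming from a Tate class. By \cite{Bl} it kills all Hodge tensors, so it lies in $\fm_s=\ker\lambda$.
\end{proof}

\subsection{Expansions and multiplicities}

Given a chart, put $a=q_1$. We use as affine coordinates $a$, the ratios $q_i/a$, and fixed generators of $\cO(\mathcal X)$. We enlarge $N_0$ when necessary.

\begin{lem}\label{series}
There are constants $C,\nu$ and vectors of polynomials $y_j$ such that $y=\sum_ja^jy_j$. The vector $y_j$ has degree at most $C(j+1)$ and height at most $C(j+1)^2$, and $(j!)^\nu y_j$ has coefficients in $\ZZ[1/N_0]$.
\end{lem}

\begin{proof}
Let $\mathfrak q=(q_1,\dots,q_r)$, and let $\nabla$ be the covariant derivative along $\sum q_i\,\partial/\partial q_i$. It acts linearly and nilpotently on $\cE/\mathfrak q\cE$. So $\nabla^\nu=\sum q_iL_i$ for some $\nu$ and fixed differential operators $L_i$.

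Let $y^{(1)}\in\cE$ be congruent to $y$ modulo $\mathfrak q$, and put $y^{(j+1)}=(1-\nabla/j)^\nu y^{(j)}$. For $|\alpha|=j$ we have
$$(1-\nabla/j)^\nu(q^\alpha e)=(-1/j)^\nu\sum_iq^\alpha q_iL_ie\;.$$
By induction $\nabla y^{(j)}$, and hence $y^{(j+1)}-y^{(j)}$, is a sum $\sum_{|\alpha|=j}q^\alpha e_\alpha$ in which the $e_\alpha$ satisfy the stated bounds. The limit of the $y^{(j)}$ is killed by $\nabla$ and is congruent to $y$ modulo $\mathfrak q$. It equals $y$, because $\nabla$ is injective on $\mathfrak q^j\cE/\mathfrak q^{j+1}\cE$ for $j\geq1$.
\end{proof}

The next lemma is the classical Wronskian estimate.

\begin{lem}\label{mult}
Let $Z$ be a complex curve of small degree mapping to $\mathcal X$ by a coordinate projection, with image not contained in the polar divisor. Let $x$ be a point of its normalization. Let $e$ be a formal horizontal section of $\cE|_Z$ at $x$, and $\xi$ a section of $\cE^\vee|_Z$ with polynomial coordinates of small degree. Then $\ord_x\xi(e)$ is small or infinite.
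\end{lem}

\begin{proof}
Choose a rational function $t$ of small degree which is a uniformizer at $x$. Let $\nabla$ be the derivative along $t\,d/dt$. Take $k$ maximal such that $\xi,\nabla\xi,\dots,\nabla^{k-1}\xi$ are independent over $\CC(Z)$. They span a submodule of $\cE^\vee_x$ whose saturation $\cF$ is stable under $\nabla$ and has nilpotent residue. Their minors have small degree, so the submodule has small colength in $\cF$.

Suppose $\xi(e)\neq0$. Then $e$ defines a non-zero horizontal section of $\cF^\vee$. This section does not vanish at $x$, since the residue has no non-zero eigenvalue. Hence some $(t\,d/dt)^j\xi(e)$ has small order, and so does $\xi(e)$.
\end{proof}

\subsection{Proof of Theorem \ref{key}}

Suppose that $D(s)\geq h^{1-o(1)}$. We discard the primes above $p$ when $p\mid N_0$ or $p\leq2\nu d+1$. Their contribution to $D(s)$ is small. Each remaining prime $\fp$ is tame, and contributes at most $d\log N\fp$. So we have $\sum\log N\fp\geq h^{1-o(1)}$, where the sum runs either over the remaining bad primes, or over the remaining good primes which ramify in $K$.

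\smallskip\noindent\emph{Case 1: bad primes.} By \eqref{triv} we may also discard the primes at which some $n_i$ exceeds a suitable small bound. There is then a small number of choices for the chart and the vector $(n_i)$. We keep the choice which carries the largest weight, and number the $q_i$ so that $n_1$ is minimal. Let $\Sigma$ be the resulting set of places. Put $N=\sum n_iN_i$. Let $z$ consist of the coordinates of $s$ and of $\lambda$. Let the $E_i$ be the components of $\lambda(N)$, where the coordinates of $\lambda$ are now treated as variables.

\smallskip\noindent\emph{Case 2: good ramified primes.} Work in a Galois closure of $K$. At each place $v$ above such a prime, some element of inertia moves $s$ to a conjugate $s'\neq s$. There is a small number of choices for $s'$, for a diagonal chart containing the reduction of $(s,s')$, and for an index maximizing $|q_i(s,s')|_v$. We keep the choice of largest weight, call the index $1$, and let $\Sigma$ be the resulting set of places. Let $z$ consist of the coordinates of $(s,s')$, of $\lambda$, and of its conjugate $\lambda'$. Let the $E_i$ be the components of $\lambda'-y\lambda$.

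\smallskip
In both cases $z$ has height at most $h^{1+o(1)}$ and is integral on $\Sigma$. For $v\in\Sigma$ we have $0<|a(z)|_v\leq p^{-1/d}$. In Case 2 this holds because both points are defined over the same tame extension of $\QQ_p^{\rm ur}$, and \'etale coordinates are injective on a residue disc. Hence $\sum_\Sigma w_v\log|a(z)|_v^{-1}\geq h^{1-o(1)}$.

By Lemma \ref{series} and the inequality $p-1>2\nu d$, the $j$-th term of $E_i(z)$ has absolute value at most $|a(z)|_v^{j/2}$. The series for $y$ converges on the part of the residue disc where all $|q_i|_v\leq|a(z)|_v$. There it agrees with the analytic section used in Lemma \ref{relations}, since the two have the same expansion along $Y$. So $E_i(z)=0$ at $v$. This proves conditions (i) and (ii) of Proposition \ref{interp}.

Let $z$ be generic in $W$. Then $W$ dominates $V$. In Case 2 it also dominates the conjugate $V'$ of $V$ in which $s'$ is generic. Let $B$ be a boundary divisor of $W$. Apply Lemma \ref{mult} to a general linear curve section through a general point of $B$. It shows that $\ord_BE_i$ is small or infinite. So Proposition \ref{interp} gives a contradiction, unless all the $E_i$ vanish identically near a general complex point of some $B$. We now rule this out.

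\smallskip\noindent\emph{No identity in Case 1.} Continue the identity $\lambda(N)=0$ to the point $z$, along all paths in the smooth part of $W$ above $\cA$. We find that $\fm_{s,\CC}$ contains the span $\fa$ of the $G_V(\CC)$-conjugates of $N$. Since $\fa\subset\fm_{V,\CC}$, the space $[\fg_{V,\CC},\fa]$ is an ideal of $\fg_{V,\CC}$ contained in $\fm_{s,\CC}$. It is zero because the pair is reduced. So $N$ commutes with $\fg_V$, and its image $H'$ is $\fg_V$-stable.

The logarithm of the monodromy around $B$ is a non-zero multiple of $N_B=\sum(\ord_Bq_i)N_i$. It lies in $\fg_{V,\CC}$, and all the $\ord_Bq_i$ are positive. So $N_B$ has image $H'$ and kills $H'$. It also kills a $\fg_V$-stable complement of $H'$, which exists by semisimplicity. Thus $N_B=0$, which is false.

\smallskip\noindent\emph{No identity in Case 2.} On the universal cover of a resolution of $W$, identify the two local systems $H$ by the parallel transport $y$ near $B$. Let $\Pi\subset G_V\times G_{V'}$ be the Zariski closure of the monodromy. It is connected and semisimple, and it maps onto both factors. The identity $\lambda'=\lambda$ holds on the whole cover. Evaluating it at all the lifts of $z$, we find that $\fm_{s'}=\fm_s$ and
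$$\gamma\lambda=\gamma'\lambda\qquad\text{for all }(\gamma,\gamma')\in\Pi\;.$$
In particular $G_V\lambda=G_{V'}\lambda$. Let $\fc\subset\End(H_\QQ)$ be the Lie algebra annihilating this orbit. It is normalized by $\fg_V$ and $\fg_{V'}$. It contains $X-X'$ for every $(X,X')\in\mathrm{Lie}\,\Pi$.

The algebra $\fc$ normalizes every $G_V$-conjugate of $\fm_s$, hence also their span. This span is $\fm_s+\fg_V=\fm_V$, since $\fm_s$ projects non-trivially to each factor of $\fg_V$. Derivations preserve a perfect ideal, so $\fc$ normalizes $\fg_V$. Therefore $[\fc,\fg_V]\subset\fc\cap\fg_V$. The right side is an ideal of $\fg_V$ which normalizes $\fm_s$, so it is zero. The conjugate pair $(V',s')$ is also reduced, so $[\fc,\fg_{V'}]=0$ as well.

For $(X_1,X_1')$ and $(X_2,X_2')$ in $\mathrm{Lie}\,\Pi$ we deduce
$$[X_1,X_2]=[X_1',X_2]=[X_1',X_2']\;.$$
As $\mathrm{Lie}\,\Pi$ is perfect, $\Pi$ lies in the diagonal. So $y$ is a global isomorphism between the two local systems. It is the identity above $B$, hence a morphism of Hodge structures there. By the theorem of the fixed part it is one everywhere. It respects lattices, polarizations and level structures. Hence $s=s'$, which is false. This finishes the proof of Theorem \ref{key}. \qed

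\section{Passing to a reduced pair}\label{secflat}

\begin{prop}\label{flat}
Let $s\in\cA(\Qb)$ be generic in $V$, with $d(s)$ small and $h(s)=h$. Suppose that $s$ is isolated in $V\cap\spc s$. Then there is a point $s^\flat\in\cA(\Qb)$, generic in some $V^\flat$, such that $(V^\flat,s^\flat)$ is reduced, $d(s^\flat)$ is small, and $h(s^\flat)=h^{1+o(1)}$.
\end{prop}

Write $\fg_V=\fg_1\oplus\fg_2$, where $\fg_2$ is the sum of the $\QQ$-simple factors contained in $\fm_s$. Let $G_V=G_1G_2$ be the corresponding decomposition. Fix a small smooth point $t$ of $V$ and a nearly reduced basis of $H_{t,\ZZ}$.

\begin{lem}\label{smallg}
In this basis, $\fg_1$ and $\fg_2$ are spanned by integer matrices whose entries have small absolute value.
\end{lem}

\begin{proof}
Let $\cF$ be the space of germs on $(V,t)$ spanned by the coordinates, in an algebraic frame of $\cT/F^0\cT$, of the horizontal sections of $\cT$. It has bounded dimension $k$. By (S3) it has a basis $f_1,\dots,f_k$ whose Taylor coefficients are small. By Lemma \ref{mult}, applied to a direct sum of copies of $\cT$, every non-zero element of $\cF$ has small order at $t$.

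So the power series $\det(f_i(x_j))$ in $(x_1,\dots,x_k)$ has small order, and its lowest homogeneous part is a small polynomial. Choose vectors of small integers at which this polynomial is non-zero. Scale them by $2^{-\sigma}$, where $\sigma$ is a small integer large enough for the lowest part to dominate. Such a $\sigma$ exists by Liouville's inequality and the analytic bound in (S3). We obtain small points $t_1,\dots,t_k$ of $V$ at which no non-zero element of $\cF$ vanishes simultaneously. They lie in half of the polydisc of (S3). By the Schwarz lemma our basis is still nearly reduced at the $t_j$.

Let $\fh$ be the Lie algebra generated by $\fm_t$ and the $\fm_{t_j}$. It is algebraic, and it is a sub-Hodge structure at each $t_j$. So $\pi_\fh$ is a Hodge class at each $t_j$, hence on the whole germ. Thus $\fh$ is an ideal of $\fm_V$ containing $J_t$, and $\fh=\fm_V$. By Proposition \ref{MW} the $\fm_{t_j}$ and $\fm_t$ are spanned by integer matrices with small entries. So is $\fm_V$, being obtained from them by a bounded number of brackets. So are its semisimple ideals, which are isolated solutions of equations of bounded degree in its structure constants.
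\end{proof}

\begin{lem}\label{index}
Let $\Gamma_i\subset G_i(\ZZ)$ be the subgroup of level $12$. Then $\Gamma_1\Gamma_2$ has small index in $G_V(\ZZ)$.
\end{lem}

\begin{proof}
Over $\CC$ the pairs $(G_1,G_2)$ fall into finitely many conjugacy classes. So the $G_i$ have bounded degree, and $F=G_1\cap G_2$ has bounded order. The multiplication $G_1\times G_2\to G_V$ is finite. By Lemma \ref{smallg} and elimination in bounded degree, there is an integer $n$ of small absolute value with the following property. Whenever $\gamma=\gamma_1\gamma_2\in G_V(\ZZ)$ with $\gamma_i\in G_i(\Qb)$, the entries of $n\gamma_1^{\pm1}$ are algebraic integers. We may assume that $|F|$ divides $n$.

For $p\nmid n$, reduction at a place above $p$ is injective on $F$. So the field generated by the entries of $\gamma_1$ and of the elements of $F$ is unramified outside $n$. It also has bounded degree. There are at most $cn^c$ such fields. Hence the connecting homomorphism $G_V(\ZZ)\to H^1(\QQ,F)$ has an image of order at most $cn^c$.

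For $\gamma$ in its kernel we can take $\gamma_1$ rational. The lattice $\gamma_1\ZZ^{2g}$ lies between $n\ZZ^{2g}$ and $n^{-1}\ZZ^{2g}$, so it takes at most $cn^c$ values. Two elements giving the same lattice lie in the same coset of $G_1(\ZZ)G_2(\ZZ)$. Passing to level $12$ costs a bounded index.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flat}]
The periods of $V$ lie in $G_V(\RR)^+\cdot J_t=\mathcal D_1\times\mathcal D_2$. Write $(x_1,x_2)$ for the period of $x$. Let $V''$ be the finite \'etale cover of the smooth locus of $V$ on which the monodromy lies in $\Gamma_1\Gamma_2$. It has small degree by Lemma \ref{index}. The formula
$$x^\flat=(x_1,t_2),$$
in which $t_2$ now denotes the second coordinate of $t$, defines a holomorphic map $V''\to\cA$. It is algebraic by Borel's theorem. Let $Z\subset V\times\cA$ be the closure of the set of pairs $(x,x^\flat)$.

\smallskip\noindent\emph{Step 1: $Z$ is small.} Degrees for the Hodge line bundle are integrals of powers of its invariant Chern form \cite{Mu}. This form splits as a sum on $\mathcal D_1\times\mathcal D_2$, so its pullback by $x\mapsto x^\flat$ is bounded by the form itself. Hence $\deg Z\leq c\,[V'':V]\deg V$ is small.

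Next consider the branch of $Z$ at $(t,t)$. Let $\Phi$ be the formal period map from $(\cA,t)$ to the Lagrangian Grassmannian of $H_{{\rm dR},t}$. It is a formal isomorphism with small Taylor coefficients. By Lemma \ref{smallg} and Proposition \ref{dR}, the de Rham realizations of the $\fg_i$ at $t$ are small. Choose in them small complements $\fu_i$ of $F^0$. For $x$ in the formal germ of $V$ there are unique formal $X_i\in\fu_i$ with
$$\Phi(x)=e^{X_1}e^{X_2}\Phi(t),\qquad\text{and then}\qquad\Phi(x^\flat)=e^{X_1}\Phi(t)\;.$$
By (S3), the Taylor coefficients of $x\mapsto x^\flat$ are small up to any small order.

By B\'ezout's theorem, a polynomial of degree at most $\deg Z$ vanishes on $Z$ if it vanishes on this branch to order greater than $(\deg Z)^2$. The polynomials of this degree which vanish on $Z$ cut out $Z$, and by (S2) they have a small basis. So $Z$ is small.

\smallskip\noindent\emph{Step 2: the point $s^\flat$.} Lift $s$ to $V''$ and let $s^\flat$ be its image. Let $V^\flat$ be the closure of the second projection of $Z$. Since $\fg_2\subset\fm_s$, the set $\{s_1\}\times\mathcal D_2$ maps into $\spc s$. As $s$ is isolated in $V\cap\spc s$, its lift is isolated in its fiber for $x\mapsto x^\flat$. So $Z$ is generically finite over both $V$ and $V^\flat$.

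It follows that $(s,s^\flat)$ is algebraic and generic in $Z$, and that $s^\flat$ is generic in $V^\flat$. Each coordinate of one of these two points is a root of a small polynomial in the coordinates of the other, whose leading coefficient does not vanish there. Thus $d(s^\flat)$ is small and $h(s^\flat)=h^{1+o(1)}$.

Finally, $\fg_{V^\flat}=\fg_1$. The complex structure of $s^\flat$ is conjugate to $J_s$ under $G_2(\RR)$, so $\fm_{s^\flat}\subset\fm_s$. This algebra contains no factor of $\fg_1$. Hence $(V^\flat,s^\flat)$ is reduced.
\end{proof}

\section{Proof of the main results}\label{final}

\subsection{Heights}

\begin{proof}[Proof of Theorem \ref{height}]
Otherwise there is a sequence of isolated Hodge points $s$ of $S$ with $h:=h(s)\to\infty$ and $d(s)$ small. Let $s$ be generic in $V$. Then $V\subset S$, so Proposition \ref{flat} gives a point $s^\flat$. Inequality \eqref{szp} for $A_{s^\flat}$ gives $D(s^\flat)\geq h^{1-o(1)}$. This contradicts Theorem \ref{key}.
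\end{proof}

\begin{proof}[Proof of Theorem \ref{uncond}(a)]
Otherwise there is for each $n$ such a point $s$ with $D(s)>n\,d(s)^nh(s)^{1-1/n}$. By \eqref{triv}, $h:=h(s)$ tends to infinity and $d(s)$ is small. Let $s$ be generic in $V\subset S$. Since $s$ is not small, $\dim V>0$. Since $s\notin S^{\rm prod}$, the algebra $\fg_V$ is $\QQ$-simple. If it were contained in $\fm_s$, then \eqref{sum} would give $V\subset\spc s$, and $s$ would not be isolated. So $(V,s)$ is reduced, and Theorem \ref{key} is contradicted.
\end{proof}

\subsection{Counting}

We follow \cite{HP16,DR}. Proposition \ref{MW} takes the place of the remaining arithmetic hypotheses of \cite{DR}.

\begin{prop}\label{count}
Let $S\subset\cA_{\Qb}$ be irreducible and let $c_0>0$. Only finitely many optimal points $s$ of $S$ satisfy $h(s)\leq c_0d(s)^{c_0}$.
\end{prop}

\begin{proof}
By Northcott's theorem it is enough to bound $d=d(s)$. View the Siegel space as a set of complex structures $J$, and let $u$ be the uniformization of the component of $\cA(\CC)$ containing $S$. Let $\Omega$ be a fundamental set which is a finite union of translates of Siegel's domain. Then $u|_\Omega$ is definable in $\RR_{\rm an,exp}$ \cite{PS}. So is the set of pairs $(\pi,J)$ with
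$$J\in\Omega\cap u^{-1}(S),\qquad\pi\in\End(\End\RR^{2g}),\qquad\pi J=J,\qquad[\pi,\ad J]=0\;.$$

The conjugates of $s$ over a field of definition of $S$ are optimal. Each conjugate $s'$ gives a point $(\pi_{\fm_{s'}},J_{s'})$ of this set. By Proposition \ref{MW}, its first coordinate is rational, with numerators and denominators at most $cd^c$. We get at least $d/c$ distinct values of $J$.

Suppose $d$ is large. We apply the counting theorem of Habegger and Pila \cite[Corollary 7.2]{HP16}, in the form stated in \cite[\S9]{DR}. It gives a continuous path $(\pi(t),J(t))$, $t\in[0,1]$, in our set. The path is analytic on $(0,1)$ and starts at one of these points. Moreover $\pi(t)$ is semialgebraic and $J(t)$ is not constant. Replacing $s$ by a conjugate, we assume that the path starts at $(\pi_{\fm_s},J_s)$.

Let $V\subset S$ be the Zariski closure of the arc $u(J(t))$. It is irreducible, of positive dimension, and contains $s$. Let $\cY$ be the complex Zariski closure of the path. It is irreducible, its projection to the coordinate $\pi$ has dimension at most one, and on it we have
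$$J^2=-1,\qquad\pi J=J,\qquad[\pi,\ad J]=0,\qquad J\in J_s+\fg_{V,\CC}\;.$$
A tangent vector to a fiber of this projection is an $X\in\fg_{V,\CC}$ with $\pi X=X$ and $XJ+JX=0$. Only its component of type $(-1,1)$ for $J$ moves the Hodge filtration defined by $J$. This component is also fixed by $\pi$. The dimension of the $\pi$-fixed part of $\fg_V^{-1,1}$ is upper semicontinuous on $\cY$. At the starting point it equals
$$e=\dim(\fm_s\cap\fg_V)^{-1,1}\;.$$
So the image of $\cY$ in the compact dual has dimension at most $e+1$.

The arc $J(t)$ lies in a positive dimensional irreducible analytic subset of $u^{-1}(V)$ which is contained in the closure of this image. The Ax--Schanuel theorem \cite{MPT} then gives
$$\dim\fg_V^{-1,1}+1\leq\dim V+(e+1)\;.$$
By \eqref{sum},
$$\delta(V)=\dim\fm_s^{-1,1}+\dim\fg_V^{-1,1}-e-\dim V\leq\dim\fm_s^{-1,1}=\delta(s)\;.$$
This contradicts the optimality of $s$.
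\end{proof}

\begin{proof}[Proof of Theorem \ref{uncond}(b)]
Part (a) and \eqref{szp} bound $h(s)^\eta$ by a polynomial in $d(s)$. Now apply Proposition \ref{count}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{height} and Proposition \ref{count}, for every $g$, every irreducible subvariety of $\cA_{\Qb}$ has finitely many optimal points.

A connected Shimura variety of abelian type is linked to a special subvariety of some $\cA$ by a finite correspondence, which is defined over $\Qb$ and respects special subvarieties. So the same finiteness holds for its subvarieties over $\Qb$.

Daw and Ren \cite[\S8]{DR} deduce Conjecture \ref{ZP} from the finiteness of optimal points, by means of the Ax--Schanuel theorem. For a given $S$, their reduction uses only the images of subvarieties of $S$ in factors of special subvarieties of $\Sh$. These factors are again of abelian type, and these images are again defined over $\Qb$. The theorem follows.
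\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
(a) Suppose that $\HL(S)$ is not Zariski-dense, and let $T$ be an irreducible component of its closure. Let $T'$ be a component of $S\cap\spc T$ containing $T$, of maximal dimension. A special subvariety $Z$ of $S$ contained in $T$ is a component of $T'\cap\spc Z$. Intersecting local lifts inside the symmetric domain of $\spc T$, we get $\delta(Z)\leq\delta(T')$. If $T\neq T'$, all these $Z$ are therefore atypical in $T$. They are Zariski-dense in $T$, which contradicts Theorem \ref{main}. So $T=T'$ is a strict special subvariety of $S$.

(b) Under the hypothesis, every strict special subvariety $Z$ of $S$ satisfies $\delta(Z)\leq\dim\spc Z<\delta(S)$. So $\HL(S)$ is a union of atypical subvarieties. It is not Zariski-dense by Theorem \ref{main}, and (a) applies.
\end{proof}

\end{document}
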